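\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ques}[thm]{Question}

\newcommand{\re}{{\upharpoonright}}
\newcommand{\M}{{\cal M}}
\newcommand{\NWD}{{\cal NWD}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\dd}{{\mathfrak d}}
\newcommand{\cof}{{\mathsf{cof}}}
\newcommand{\cf}{{\mathrm{cf}}}
\newcommand{\lh}{{\mathrm{lh}}}
\newcommand{\rk}{{\mathrm{rk}}}
\newcommand{\ran}{{\mathrm{ran}}}
\newcommand{\dom}{{\mathrm{dom}}}
\newcommand{\sub}{\subseteq}
\newcommand{\sem}{\setminus}
\newcommand{\ha}{{}^\frown}

\title{The cofinality of the higher meager ideal\\ and the Jech--Prikry problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
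Let $\kappa$ be regular uncountable and $\lambda=2^{<\kappa}$. Brendle proved $\cof(\M_\kappa)\geq\dd^\lambda_\kappa$ and asked whether $\cof(\M_\kappa)<2^\lambda$ is possible when $\lambda>\kappa$. We strengthen his bound and show that for $\lambda\geq\kappa^{++}$ we have $\cof(\M_\kappa)=2^\lambda$, unless $\cof(\M_\kappa)>\lambda^{+\omega}$ and there is an inner model with a measurable cardinal. For $\lambda=\kappa^+$ we answer the question positively, starting from an inaccessible cardinal. The same forcing, without large cardinals, solves the problem of Jech and Prikry: there may be a dominating family in $\omega^{\omega_1}$ of size $\aleph_2$ while the continuum is arbitrarily large.
\end{abstract}

\section{Introduction}

For regular uncountable $\kappa$, the cones $[\sigma]$ with $\sigma\in2^{<\kappa}$ generate a topology on $2^\kappa$. Write $\NWD_\kappa$ for its nowhere dense sets, $\M_\kappa$ for the unions of $\kappa$ many of them, and $\cof(\M_\kappa)$ for the least size of a cofinal subfamily of $\M_\kappa$. Counting open sets gives $\cof(\M_\kappa)\leq2^{2^{<\kappa}}$. Lower bounds come from dominating numbers. For regular $\kappa\leq\lambda$, call a function $S:\lambda\to[\lambda]^{<\kappa}$ a {\em slalom}, and say that it {\em captures} $f\in\lambda^\lambda$ if $f(\gamma)\in S(\gamma)$ for all $\gamma$. Let
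\begin{itemize}
\item $\dd^\lambda_\kappa$ be the cofinality of $\kappa^\lambda$ under everywhere domination, and
\item $\dd^\lambda_\kappa(\in)$ the least number of slaloms needed to capture all of $\lambda^\lambda$.
\end{itemize}
For $\cf(\lambda)\geq\kappa$, eventual domination gives the same number $\dd^\lambda_\kappa$~\cite[Proposition 12]{Br22}.

Put $\lambda=2^{<\kappa}$. Continuing~\cite{BBFM18}, Brendle~\cite{Br22} proved:
\begin{enumerate}
\item[(i)] $\cof(\M_\kappa)\geq\dd^\lambda_\kappa$ (Theorem 1 and Corollary 2, his main result),
\item[(ii)] $\cof(\M_\kappa)\geq\dd^\lambda_\lambda$ if $\lambda$ is regular (Corollary 5), and
\item[(iii)] $\cof(\M_\kappa)=2^\lambda$ if $\lambda\geq\kappa^{++}$ and $\lambda^\lambda$ contains an almost disjoint family of size $2^\lambda$ (Theorem 6). Such a family may fail to exist.
\end{enumerate}
He asked whether $\cof(\M_\kappa)<2^\lambda$ is consistent in the {\em degenerate case} $\lambda>\kappa$ (Question 11). By (i), this requires a model of $\dd^\lambda_\kappa<2^\lambda$ with $\lambda>\kappa$ and $\lambda\geq2^{<\kappa}$ (Question 16). The first instance of the latter problem, $\dd^{\omega_1}_\omega<2^{\aleph_1}$, is due to Jech and Prikry~\cite{JP79,JP84} (Question 17). The partial answers known to us all give equality. Jech and Prikry obtained it for $2^{\aleph_0}<\min\{2^{\aleph_1},\aleph_{\omega_1}\}$. It also holds if $\lambda^\kappa=\lambda$ (see Hathaway~\cite{Ha14}), and for inaccessible $\lambda$ (van der Vlugt~\cite{vdV23}). Hayashi~\cite{Hay25} gives lower bounds for singular $\lambda$.

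We answer all three questions positively, and show that the cases $\lambda=\kappa^+$ and $\lambda\geq\kappa^{++}$ behave differently.
\begin{enumerate}
\item[(A)] For $\lambda=2^{<\kappa}$ we have $\cof(\M_\kappa)\geq\dd^\lambda_\kappa(\in)$, which implies both (i) and (ii). If $\lambda\geq\kappa^{++}$, then $\cof(\M_\kappa)\geq\min\{2^\lambda,(\lambda^{+\omega})^+\}$, and $\cof(\M_\kappa)=2^\lambda$ unless there is an inner model with a measurable cardinal.
\item[(B)] Relative to an inaccessible, it is consistent that $2^{<\omega_1}=\aleph_2$ and $\cof(\M_{\omega_1})=\aleph_3$, while $2^{\aleph_1}=2^{\aleph_2}$ is arbitrarily large.
\item[(C)] Relative to ZFC, it is consistent that $\dd^{\omega_1}_\omega=\aleph_2$, while $2^{\aleph_0}=2^{\aleph_1}$ is arbitrarily large.
\end{enumerate}
The values $\aleph_3$ in (B) and $\aleph_2$ in (C) are the least possible. We do not know whether the proviso in (A) or the inaccessible in (B) can be removed.

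Section~\ref{ZFC} proves (A). Section~\ref{models} contains the forcing construction and (B). In Section~\ref{dominating} we deduce (C), show that it has no analog at $\omega_2$ in the absence of large cardinals, and state the remaining questions.

\bigskip

{\sc Preliminaries.} A set is {\em small} if its size is less than $\kappa$. Taking suprema shows $\dd^\lambda_\kappa(\in)\geq\dd^\lambda_\nu$ for all regular $\nu\in[\kappa,\lambda]$. Both $\dd^\lambda_\kappa(\in)$ and $\dd^\lambda_\kappa$ have cofinality greater than $\lambda$: given $\lambda$ many families of smaller size, split $\lambda$ into $\lambda$ pieces of size $\lambda$ and defeat one family on each piece. We write $\Theta$ for a sufficiently large regular cardinal.

\section{ZFC results}
\label{ZFC}

The first proof follows the pattern of~\cite[Theorem 1]{Br22}, with the occurrence of a given string taking over the role of length.

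\begin{thm}\label{slalom}
Let $\kappa$ be regular uncountable and $\lambda=2^{<\kappa}$. One can assign to each $f\in\lambda^\lambda$ a set $\Phi_-(f)\in\NWD_\kappa$, and to each $A\in\M_\kappa$ a family $\Phi_+(A)$ of at most $\lambda$ slaloms, so that $\Phi_-(f)\sub A$ only if a member of $\Phi_+(A)$ captures $f$. Hence $\cof(\M_\kappa)\geq\dd^\lambda_\kappa(\in)$.
\end{thm}

\begin{proof}
The sequences $0^{\lh(\tau)}\ha1\ha\tau$, $\tau\in2^{<\kappa}$, form an antichain. List it without repetition as $\{\tilde\sigma\}\cup\{\sigma_\gamma:\gamma<\lambda\}$. An {\em $f$-block} is a sequence $\sigma_\gamma\ha\tau$ such that $\tau$ ends in $\sigma_{f(\gamma)}$ and no proper initial segment of $\tau$ does. The $f$-blocks together with $\tilde\sigma$ again form an antichain. Let $\Phi_-(f)$ consist of all concatenations of $\kappa$ many $f$-blocks. If $[\sigma]$ meets $\Phi_-(f)$, then some concatenation $\sigma'\in2^{<\kappa}$ of $f$-blocks extends $\sigma$, and $[\sigma'\ha\tilde\sigma]$ misses $\Phi_-(f)$. So $\Phi_-(f)$ is nowhere dense.

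Write $A$ as an increasing union of nowhere dense sets $A_\alpha$, $\alpha<\kappa$. For $\sigma\in2^{<\kappa}$ and $\gamma<\lambda$ choose $\tau=\tau_{\sigma,\gamma}$ with $[\sigma\ha\sigma_\gamma\ha\tau]\cap A_{\lh(\sigma)}=\emptyset$. Let $S_\sigma(\gamma)$ be the set of $\xi$ such that $\sigma_\xi$ occurs as a segment of $\tau$. This set is small, since at most one $\sigma_\xi$ starts at each position. Put $\Phi_+(A)=\{S_\sigma:\sigma\in2^{<\kappa}\}$.

Suppose no $S_\sigma$ captures $f$. Given $\sigma$, take $\gamma$ with $f(\gamma)\notin S_\sigma(\gamma)$. The shortest initial segment of $\tau_{\sigma,\gamma}\ha\sigma_{f(\gamma)}$ that ends in $\sigma_{f(\gamma)}$ extends $\tau_{\sigma,\gamma}$. So appending a suitable $f$-block to $\sigma$ yields a cone disjoint from $A_{\lh(\sigma)}$. Doing this $\kappa$ times produces a point of $\Phi_-(f)\sem A$. The last assertion follows because $\dd^\lambda_\kappa(\in)>\lambda$.
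\end{proof}

The reduction to a narrow tree in the next proof is in the spirit of Jech and Prikry. The new point is the treatment of trees of height $\kappa$.

\begin{thm}\label{gap}
Let $\kappa$ be regular, possibly $\omega$, and let $\lambda\geq\max\{\kappa^{++},2^{<\kappa}\}$. If $\theta\geq\dd^\lambda_\kappa(\in)$ and $([\theta]^\lambda,\sub)$ has cofinality $\theta$, then $\theta\geq2^\lambda$.
\end{thm}

\begin{proof}
Covering the range of a function first and then using slaloms, we get:
\begin{itemize}
\item[$(*)$] if $|Y|\leq\theta$ and $\tau\leq\lambda$, then $Y^\tau$ is the union of at most $\theta$ products of small sets.
\end{itemize}
Suppose $\nu\leq\lambda$ is least with $2^\nu>\theta$. Let $(\nu_i:i<\cf(\nu))$ be increasing and cofinal in $\nu$. Applying $(*)$ to $Y=2^{<\nu}$, we find $Z\sub2^\nu$ with $|Z|>\theta$ such that each $Z_i=\{z\re\nu_i:z\in Z\}$ is small. If $\cf(\nu)<\kappa$, then $|Z|\leq2^{<\kappa}$. If $\cf(\nu)>\kappa$, then $|Z|<\kappa$, since any $\kappa$ members of $Z$ would be separated by a single $\nu_i$. So $\cf(\nu)=\kappa$, and $\bigcup_iZ_i$ has size at most $\kappa$.

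By $(*)$ there is a dominating family $\cal G$ of at most $\theta$ functions from $\kappa^{++}$ to $\kappa$. Also by $(*)$, there is a cofinal ${\cal W}\sub[{\cal G}]^{\leq\kappa^+}$ of size at most $\theta$. Well-order $Z$ and $\cal G$. For $W\sub\cal G$, $\delta\leq\kappa^{++}$ and $x\in Z^\delta$, define the {\em run} of $(W,x)$ by recursion on $\zeta<\kappa^+$:
\begin{itemize}
\item for each $s<\kappa^{++}$, $y_\zeta(s)$ is the least member of $Z$, if any, that extends none of the sequences $y_\xi(s)\re\nu_{g_\xi(s)}$, $\xi<\zeta$;
\item $g_\zeta$ is the least $g\in W$ such that for all $s<\delta$, if $y_\zeta(s)$ is defined and different from $x(s)$, then the two differ below $\nu_{g(s)}$. If there is no such $g$, the run stops.
\end{itemize}
Since $|Z|>\theta$, we can recursively choose $x\in Z^{\kappa^{++}}$ such that $x(\delta)$ is none of the points $y_\zeta(\delta)$ occurring in the runs of $(W,x\re\delta)$, $W\in\cal W$.

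Now consider the run of $({\cal G},x)$, which never stops. Take $W\in\cal W$ containing all its $g_\zeta$. Each $g\in W$ preceding some $g_\zeta$ violates the requirement of step $\zeta$ at some $s$. There are at most $\kappa^+$ such pairs $(g,\zeta)$, so some $\delta<\kappa^{++}$ lies above a witness for each. By induction on $\zeta$, the run of $(W,x\re\delta)$ is the same as the run of $({\cal G},x)$. Hence $x(\delta)$ is none of the $y_\zeta(\delta)$. By the choice of $g_\zeta$, it then extends none of the sequences $y_\zeta(\delta)\re\nu_{g_\zeta(\delta)}$, so all $y_\zeta(\delta)$ are defined. These $\kappa^+$ sequences are pairwise distinct by the first clause, and they lie in $\bigcup_iZ_i$, a contradiction.
\end{proof}

\begin{cor}\label{zfccor}
Let $\kappa$ be regular and $\lambda\geq\max\{\kappa^{++},2^{<\kappa}\}$. Then $\dd^\lambda_\kappa(\in)=2^\lambda$, provided $\dd^\lambda_\kappa(\in)\leq\lambda^{+\omega}$ or there is no inner model with a measurable cardinal. In particular (A) holds.
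\end{cor}

\begin{proof}
Let $\theta=\dd^\lambda_\kappa(\in)$, so $\cf(\theta)>\lambda$. It suffices to see that $[\theta]^\lambda$ has cofinality $\theta$. In the first case $\theta=\lambda^{+n}$ for some $n$, and this follows by induction on $n$. In the second case, by Dodd and Jensen~\cite{DJ82}, there is an inner model of GCH in which every uncountable set of ordinals is covered by a set of the same cardinality. Members of $[\theta]^\lambda$ are bounded in $\theta$, and that model contains only $\theta$ bounded subsets of $\theta$. For (A), use Theorem~\ref{slalom}.
\end{proof}

\section{Models}
\label{models}

In this section the ground model $V$ satisfies GCH, $\kappa$ is $\omega$ or strongly inaccessible, $\lambda=\kappa^+$, $\mu=\kappa^{++}$, and $\chi$ is a cardinal of cofinality greater than $\mu$.

\begin{thm}\label{main}
There are generic extensions $V\sub V_2\sub V_3$ with the same cofinalities and the same $<\kappa$-sequences such that $2^\lambda=\mu$ in $V_2$, $2^\kappa=2^\lambda=\chi$ in $V_3$, and:
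\begin{enumerate}
\item[(a)] for every $f:\lambda\to\mathrm{Ord}$ in $V_3$ there is a sequence $(S(j):j<\lambda)\in V_2$ of small sets with $f(j)\in S(j)$ for all $j$;
\item[(b)] for every sequence $(O_j:j<\lambda)\in V_3$ of open dense subsets of the tree $\lambda^{<\kappa}$ there is a sequence $(O'_j:j<\lambda)\in V_2$ of dense sets with $O_j'\sub O_j$ for all $j$.
\end{enumerate}
\end{thm}

The proof has three steps. The last one forces with partial functions from $\chi$ to $2$, much as in Grigorieff~\cite{Gr71}. Up to small changes, its conditions are copies of only $\mu$ many functions. These are added in the second step, and their genericity takes the place of fusion, an idea going back to Jensen~\cite{Je70}. The second step is modeled on Koszmider's ccc forcing for a strong chain in ${\cal P}(\omega_1)/\mathrm{Fin}$~\cite{Ko98}. The first step supplies the copying maps. It adds a variant of Velleman's morasses with linear limits~\cite{Ve84}, together with a function having the familiar properties of Todor\v cevi\'c's $\rho$~\cite{To07}. No results from these papers are assumed.

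\bigskip

\noindent{\sc First step: the frame.} A {\em frame} has an ordinal $\leq\mu$ as its set of {\em levels}. It consists of ordinals $\rho(\xi,\eta)<\lambda$ for levels $\xi\leq\eta$, functions $e_\eta\in2^\eta$, and a set $R_\eta$ for each level other than the last. Put
\[X_\alpha(\eta)=\{\xi\leq\eta:\rho(\xi,\eta)\leq\alpha\},\qquad\Delta(\zeta,\eta)=\{\xi<\zeta:e_\zeta(\xi)\neq e_\eta(\xi)\}.\]
We require, for all $\alpha<\lambda$ and $\zeta\leq\eta$:
\begin{enumerate}
\item[(F1)] $\rho(\eta,\eta)=0$, $|X_\alpha(\eta)|\leq\kappa$, and $\zeta\in X_\alpha(\eta)$ implies $X_\alpha(\zeta)=X_\alpha(\eta)\cap(\zeta+1)$.
\item[(F2)] $\Delta(\zeta,\eta)$ is a finite subset of $X_{\rho(\zeta,\eta)}(\eta)$.
\item[(F3)] If $\zeta$ is a limit, then $\rho(\xi,\zeta)\leq\rho(\xi,\eta)$ for all sufficiently large $\xi<\zeta$.
\item[(F4)] If $\cf(\eta)=\lambda$, then for club many $\sigma<\eta$ we have $\rho(\xi,\sigma)=\rho(\xi,\eta)$ for all $\xi<\sigma$.
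\end{enumerate}
For $t=(o,z)\in\lambda\times2^\eta$ write $o(t)=o$ (the {\em origin}), $\lh(t)=\eta$, $t(\xi)=z(\xi)$ and $t\re\xi=(o,z\re\xi)$. Call $t$ a {\em node} of level $\eta$ if $t(\xi)=0$ whenever $t\re\xi\in R_\xi$, and the set
\[D(t)=\{\xi<\eta:t\re\xi\notin R_\xi\text{ and }t(\xi)\neq e_\eta(\xi)\}\]
is finite. Let $T_\eta$ be the set of these nodes. We also require $R_\eta\sub T_\eta$. A node is determined by its level, its origin and $D(t)$, so $|T_\eta|=\lambda$. For $t\in T_\eta$ and $\zeta\leq\eta$,
\begin{equation}\label{dev}
D(t\re\zeta)\mathbin{\triangle}(D(t)\cap\zeta)\sub\Delta(\zeta,\eta).
\end{equation}
Thus the nodes form a tree $(T,\prec)$ under restriction.

For finite $d\sub[\zeta,\eta)$ the {\em transition map} $f^d_{\zeta\eta}:T_\zeta\to T_\eta$ sends $s$ to the node $t\succeq s$ with the following property: for $\xi\in[\zeta,\eta)$ with $t\re\xi\notin R_\xi$, we have $t(\xi)\neq e_\eta(\xi)$ iff $\xi\in d$. By (F2), transition maps are closed under composition. For injections $\psi:T_\zeta\to\chi$ and $\psi':T_\eta\to\chi$, write $\psi\unlhd\psi'$ if $\psi=\psi'\circ f$ for a transition map $f$.

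\begin{lem}\label{frame}
Some cofinality preserving extension $V_1$, with no new $\lambda$-sequences and with $\chi^\mu=\chi$, contains a frame with $\mu$ levels and a family $\Psi$ of injections $\psi:T_{\eta_\psi}\to\chi$ such that:
\begin{enumerate}
\item[(i)] any $\lambda$ members of $\Psi$ have a $\unlhd$-upper bound in $\Psi$;
\item[(ii)] there are $\chi$ pairwise disjoint sets of the form $\psi[Y]$, where $\psi\in\Psi$ and $Y$ consists of $\kappa$ nodes with distinct origins;
\item[(iii)] for each $y\in H(\Theta)$ there are $M\prec H(\Theta)$ and $\psi\in\Psi$ such that $y\in M$, $\lambda\sub M$, $M^\kappa\sub M$, $M\cap\mu=\eta_\psi$, $\ran(\psi)\sub M$, and $\psi'\unlhd\psi$ for all $\psi'\in\Psi\cap M$.
\end{enumerate}
\end{lem}

\begin{proof}
Conditions in $\FF$ are pairs consisting of a frame with a last level $\gamma<\mu$ and an injection $\psi:T_\gamma\to\chi$. Stronger conditions end-extend the frame and increase $\psi$ in $\unlhd$.

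We first describe how to add one level. Choose $R_\gamma\sub T_\gamma$, $\zeta\leq\gamma$, a finite $d\sub[\zeta,\gamma)$, and $\alpha$ with $d\cup\{\zeta\}\sub X_\alpha(\gamma)$. Let $e_{\gamma+1}$ extend $e_\zeta$, differ from $e_\gamma$ on $[\zeta,\gamma)$ exactly at $d$, and end in $0$. Put
\[\rho(\xi,\gamma+1)=\begin{cases}\rho(\xi,\zeta)&\text{if }\xi<\zeta,\\ \max\{\alpha,\rho(\xi,\gamma)\}&\text{if }\zeta\leq\xi\leq\gamma.\end{cases}\]
Then $X_\beta(\gamma+1)\cap(\gamma+1)$ equals $X_\beta(\zeta)\cap\zeta$ for $\beta<\alpha$ and $X_\beta(\gamma)$ for $\beta\geq\alpha$. This gives (F1), and (F3) is inherited from $\zeta$ and $\gamma$. For (F2), note that $\Delta(\xi,\gamma+1)$ equals $\Delta(\xi,\zeta)$ if $\xi<\zeta$, and is included in $\Delta(\xi,\gamma)\cup\Delta(\zeta,\gamma)\cup d$ otherwise. The new injection sends $t\ha0$ to $\psi(t)$, and sends the nodes $t\ha1$, $t\notin R_\gamma$, to arbitrary new values.

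There are $\mu$ frames of length less than $\mu$, and $\mu^\lambda=\mu$. So by the $\Delta$-system lemma, among $\mu^+$ conditions there are two with the same frame whose injections $\psi,\psi'$ satisfy: $\psi(t)=\psi'(t')$ implies $t=t'$. Add a level with $R_\gamma=\{t:\psi(t)=\psi'(t)\}$, sending $t\ha1$ to $\psi'(t)$. This extends both conditions. Thus $\FF$ is $\mu^+$-cc, and it has size $\chi$.

Next we show that $\FF$ is $(\lambda+1)$-strategically closed. Let our $j$-th move have last level $\eta_j$ and injection $\psi_j$. Suppose the opponent extends it to a condition with last level $\gamma$ and injection $\psi$, where $\psi_j=\psi\circ f^d_{\eta_j\gamma}$. We add a level using $\zeta=\eta_j$, this $d$, some $\alpha\geq j$, and $R_\gamma=T_\gamma$. This maintains, for $i<j$,
\[e_{\eta_i}\sub e_{\eta_j},\qquad\rho(\xi,\eta_i)=\rho(\xi,\eta_j)\text{ for }\xi<\eta_i,\qquad\psi_i=\psi_j\circ f^\emptyset_{\eta_i\eta_j},\]
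and $\rho(\xi,\eta_j)\geq i$ for $\eta_i\leq\xi<\eta_j$. At a limit $j\leq\lambda$ let $\eta_j=\sup_{i<j}\eta_i$, and use the displayed equations as definitions. As each $D(t)$ is finite, they define $\psi_j$ on all of $T_{\eta_j}$. The bound $\rho(\xi,\eta_j)\geq i$ ensures $|X_\beta(\eta_j)|\leq\kappa$. The club $\{\eta_i:i<j\}$ witnesses (F4), and the other requirements are inherited.

So $\FF$ adds no $\lambda$-sequences and preserves cofinalities and $\chi^\mu=\chi$. The generic frame has $\mu$ levels. Let $\Psi$ consist of the injections occurring in the generic filter $H$. By distributivity, any $\lambda$ members of $H$ have a lower bound in $H$, which gives (i). For (ii), partition $\chi$ in $V$ into $\chi$ sets of size $\mu$. Any condition can be extended with $R_\gamma=\emptyset$ and with all new values in a prescribed piece.

For (iii), fix a condition and a name $\dot y$. In $V$, build a continuous $\in$-chain $(M_j:j\leq\lambda)$ of elementary submodels of $H(\Theta)$ of size $\lambda$. Let $M_0$ include $\lambda$ and contain these objects, $\FF$ and the strategy, and let $M_{j+1}^\kappa\sub M_{j+1}$. Play the game from the given condition, with the opponent's $j$-th move chosen in $M_{j+1}$ and in all open dense sets from $M_j$. The proper initial segments of the play belong to $M_\lambda$ by closure. If $H$ contains the final move, then $M=M_\lambda[H]$ is a $\kappa$-closed elementary submodel of $H(\Theta)^{V_1}$ with $M\cap V=M_\lambda$, and every member of $H\cap M$ is extended by some move. So $M$ and $\psi_\lambda$ are as required.
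\end{proof}

\bigskip

\noindent{\sc Second step: the coloring.} Work in $V_1$. For $t\in T_\eta$ and $s\prec t$, define the {\em rank} and the {\em cost}
\begin{align*}
\rk(t)&=\min\{\alpha:o(t)\leq\alpha\text{ and }D(t)\sub X_\alpha(\eta)\},\\
c(s,t)&=\min\{\alpha:\{\lh(s)\}\cup(D(t)\sem\lh(s))\sub X_\alpha(\eta)\}.
\end{align*}
Each level has at most $\kappa$ nodes of rank $\leq\alpha$. If $u\prec t$ and $c(u,t)\leq\alpha$, then (F1), (F2) and \eqref{dev} give
\begin{equation}\label{ultra}
\rk(u)\leq\alpha\iff\rk(t)\leq\alpha,\qquad c(s,u)\leq\alpha\iff c(s,t)\leq\alpha\quad(s\prec u).
\end{equation}
Call $(s,t)$ a {\em link}, written $s\to t$, if $s=t$, or if $s\prec t$ and $c(s,t)<\rk(t)$. By \eqref{ultra} the last inequality is equivalent to $c(s,t)<\rk(s)$, and we have:
\begin{enumerate}
\item[(L1)] If $s\to t$, then $\rk(s)=\rk(t)$ and $\lh(s)\in X_{\rk(t)}(\lh(t))$.
\item[(L2)] If $u\to t$ and $s\preceq u$, then $s\to u$ iff $s\to t$.
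\item[(L3)] If $s\to t$ and $\xi\in D(t)\sem\lh(s)$, then $s\to t\re\xi\to t$.
\end{enumerate}
For (L3), use $c(t\re\xi,t)\leq c(s,t)$ and (L2).

Order $\{0,1,*\}$ by putting $*$ below the incomparable elements $0$ and $1$. A function $b$ into this set {\em respects} $(s,t)$ if $b(s)\leq b(t)$. A {\em coloring} of $Y\sub T$ is such a function on $Y$ that respects all links within $Y$. Every coloring $b$ of $Y$ extends to $T$: give $t$ the value $i\in2$ if $s\to t$ for some $s\in Y$ with $b(s)=i$, and the value $*$ if there is no such $i$. By (L2) this is well defined and is a coloring.

Call $E\sub\mu$ {\em closed} if $\Delta(\zeta,\eta)\sub E$ for all $\zeta<\eta$ in $E$. A set with maximum $\eta$ is closed as soon as it includes $\Delta(\zeta,\eta)$ for each of its members $\zeta$. So by K\"onig's lemma finite sets have finite closure, and small sets have small closure. For small closed $E$ and small $A\sub\lambda$, let $T_E=\bigcup_{\eta\in E}T_\eta$ and
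\[K(E,A)=\{t\in T_E:o(t)\in A\text{ and }D(t)\sub E\}.\]
This set is small. An {\em $E$-pair} is a pair $s\prec t$ in $T_E$ with $D(t)\sem\lh(s)\sub E$. By \eqref{dev}, either both or none of its members lie in $K(E,A)$.

A condition in $\QQ$ is a triple $r=(E,A,w)$ with $E,A$ as above and $w$ a coloring of $K=K(E,A)$. The $E$-pairs outside $K$ are {\em promised} by $r$. Put $(E',A',w')\leq r$ if $E\sub E'$, $A\sub A'$, $w\sub w'$, and $w'$ respects all pairs within $K'=K(E',A')$ that are promised by $r$. The remaining pairs promised by $r$ are promised by the stronger condition, so $\leq$ is transitive. Taking unions shows that $\QQ$ is $<\kappa$-closed, and $|\QQ|=\mu$.

A coloring $b$ of $T$ {\em satisfies} $r$ if it extends $w$ and respects all promised pairs. It then satisfies all weaker conditions. Moreover, for any larger admissible $E',A'$,
\begin{equation}\label{ext}
(E',A',b\re K(E',A'))\leq r.
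\end{equation}

\begin{lem}\label{sat}
Every condition $r$ is satisfied by a coloring with value $*$ at all nodes whose origin is not in $A$.
\end{lem}

\begin{proof}
Extend $w$ to a coloring $w_1$ of $T$. Define $b$ on $T_E$ as follows. Let $b=w$ on $K$, and $b(t)=*$ if $o(t)\notin A$. For the remaining $t$ let $b(t)=w_1(t\re\xi)$, where $\xi=\min(D(t)\sem E)$. Let $s\prec t$ in $T_E$. If $t\in K$, then $s\in K$. If $s\notin K$, then $b(s)=b(t)$ by \eqref{dev}. If $s\in K$, $t\notin K$ and $s\to t$, then $s\to t\re\xi$ by (L3), so $b(s)\leq b(t)$. Thus $b$ is a coloring of $T_E$ respecting the promised pairs. Extend it to $T$ as above.
\end{proof}

\begin{lem}\label{cc}
$\QQ$ is $\lambda$-cc.
\end{lem}

\begin{proof}
Suppose $\cal A$ is an antichain of size $\lambda$, and let $\eta^*<\mu$ lie above all levels occurring in it. Take a $<\kappa$-closed $N\prec H(\Theta)$ of size $\kappa$ which includes $\kappa$ and contains the frame, $\cal A$ and $\eta^*$. Let $\delta=N\cap\lambda$. Small subsets of $\delta$ are bounded in $\delta$. For a level $\eta\in N$ and $\xi\leq\eta$, we have $\xi\in N$ iff $\rho(\xi,\eta)<\delta$. So a node lies in $N$ iff its level does and its rank is below $\delta$. By (L1), $s\to t\in N$ implies $s\in N$. For $\gamma\leq\eta^*$ let $\bar\gamma=\min(N\sem\gamma)$.

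\begin{claim}\label{trace}
For each $\gamma\leq\eta^*$ there is $\alpha_0<\delta$ such that $\rho(\xi,\eta^*)\leq\max\{\rho(\xi,\gamma),\alpha_0\}$ for all $\xi\in N\cap(\gamma+1)$.
\end{claim}

\begin{proof}
Only the set $B$ of those $\xi\in N\cap(\gamma+1)$ with $\rho(\xi,\gamma)<\delta$ matters. For $\xi_1\in B$, the ordinal $\max\{\rho(\xi_1,\gamma),\rho(\xi_1,\eta^*)\}$ works for all $\xi\leq\xi_1$, by (F1). So assume $B$ is nonempty and has no maximum, and let $\sigma=\sup B$. If $\sigma\neq\bar\sigma$, then $\cf(\bar\sigma)=\lambda$ and $\sigma$ belongs to every club of $\bar\sigma$ in $N$. In either case, (F3) and (F4) give $\rho(\xi,\bar\sigma)=\rho(\xi,\sigma)\leq\rho(\xi,\gamma)$ for all $\xi<\sigma$ above some $\xi_1\in B$. For these $\xi$ the ordinal $\rho(\bar\sigma,\eta^*)$ works.
\end{proof}

Choose $r=(E,A,w)$ below a member of ${\cal A}\sem N$ such that $\max E=\eta^*$ and $\bar\gamma\in E$ for all $\gamma\in E$. This is possible by \eqref{ext}: after adding the $\bar\gamma$ to a closed set with maximum $\eta^*$, closing off adds only members of $N$. Let $E_0=E\cap N$, $A_0=A\cap N$ and $K_0=K(E_0,A_0)=K\cap N$. Fix $\alpha_0<\delta$ which works in the claim for all $\gamma\in E$, and such that $A_0\sub\alpha_0$ and $E_0\sub X:=X_{\alpha_0}(\eta^*)$. By elementarity there is $r'=(E',A',w')\in N$ below a member of ${\cal A}\cap N$ with
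\[\max E'=\eta^*,\quad E'\cap X=E_0,\quad A'\cap(\alpha_0+1)=A_0,\quad w'\supseteq w\re K_0.\]
We show that $r$ and $r'$ are compatible, which is a contradiction. Note that
\begin{equation}\label{low}
\text{a node of $K'$ with level in $X$ lies in $K_0$ iff its rank is at most $\alpha_0$.}
\end{equation}

The set $E\cup E'$ is closed. Let $K^*=K(E\cup E',A\cup A')$, so that $K^*\cap N=K'$. A pair within $K^*$ promised by $r'$ has cost below $\delta$ and its members have rank at least $\delta$, so it is a link. It therefore suffices to find a coloring $w^*$ of $Y=K'\cup(K^*\cap T_E)$ that extends $w$ and $w'$ and respects the pairs in $Y$ promised by $r$. Any extension of $w^*$ to a coloring of $K^*$ then gives a common extension of $r$ and $r'$.

For $t\in Y$ define $D^*(t)$ like $D(t)$, but using $e_{\eta^*}$. The two sets differ only on $\Delta(\lh(t),\eta^*)$, and $D^*(t\re\zeta)=D^*(t)\cap\zeta$. For $t\in Y$ with $o(t)\in N$ we define a node $\bar t\in K'$. If $t\in N$, let $\bar t=t$. Otherwise let $\gamma\in E$ be the least member of $(D^*(t)\cup\{\lh(t)\})\sem N$, and let $\bar t$ be the node of level $\bar\gamma$ above $t\re\gamma$ with $D^*(\bar t)=D^*(t)\cap\gamma$. For $t\in T_E$, the level of $\bar t$ is in $E_0$. Since $[\gamma,\bar\gamma)$ is disjoint from $N$, for $s\prec t$ we have
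\begin{equation}\label{shadow}
\bar s\preceq\bar t\quad\text{and}\quad D^*(\bar t)\sem\lh(\bar s)\sub(D^*(t)\sem\lh(s))\cap N.
\end{equation}
Call $t\in Y\cap T_E$ {\em new} if $o(t)\in N$ and $\bar t\notin K_0$. No member of $K$ is new. Fix a coloring $b$ satisfying $r$. Let $w^*=w'$ on $K'$, let $w^*(t)=w'(\bar t)$ for new $t$, and let $w^*(t)=b(t)$ for the other $t\in Y\cap T_E$. These clauses agree where they overlap, and $w^*\supseteq w\cup w'$.

Let $s\prec t$ in $Y$ be a link or a pair promised by $r$. If $o(t)\notin N$, then $w^*$ agrees with $b$ on $s$ and $t$. If the pair is a link and $t\in N$, then $s\in N$ and $w^*$ agrees with $w'$ on both. So assume $o(t)\in N$. Two cases remain.

{\em Case 1: $s\to t$, $s\in N$ and $t\notin N$.} Let $\alpha=\rk(s)=\rk(t)$. We have $D(\bar t)\sub(D(t)\cap N)\cup E_0$, and we apply the claim to $\gamma=\lh(t)$. If $\alpha\leq\alpha_0$, it gives $\lh(s)\in X$ and $D(\bar t)\sub X$. So $s,\bar t\in K_0$ by \eqref{low}, and $w^*(s)=b(s)\leq b(t)=w^*(t)$. If $\alpha>\alpha_0$, it gives $c(s,\bar t)\leq\max\{c(s,t),\alpha_0\}<\alpha$, so $s\to\bar t$. Then $\bar t$ has rank $\alpha$, so $t$ is new and $w^*(s)=w'(s)\leq w'(\bar t)=w^*(t)$.

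{\em Case 2: the pair is promised by $r$, or it is a link with $s\notin N$.} Then $s,t\in T_E$. We claim that $D^*(\bar t)\sem\lh(\bar s)\sub E_0$. By \eqref{shadow}, a counterexample $\xi$ would belong to $D(t)\sem\lh(s)$ and to $N\sem E$. This is impossible for an $E$-pair. For a link, (L3) would give $s\to t\re\xi=\bar t\re\xi\in N$, and so $s\in N$. Hence either $\bar s=\bar t$, or $(\bar s,\bar t)$ is an $E_0$-pair, whose cost is at most $\alpha_0$. So $s$ is new iff $t$ is. If neither is new, $w^*$ agrees with $b$ on them. If both are new, then $\rk(\bar t)>\alpha_0$ by \eqref{low}, so $\bar s\to\bar t$ and $w^*(s)=w'(\bar s)\leq w'(\bar t)=w^*(t)$.
\end{proof}

Let $V_2$ be a $\QQ$-generic extension of $V_1$. Cofinalities are preserved, and $2^\lambda=\mu$ and $\chi^\mu=\chi$ still hold. The generic filter yields a coloring $g$ of $T$ that satisfies all its members. By density, using \eqref{ext} and Lemma~\ref{sat}:
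\begin{enumerate}
\item[(G1)] For each transition map $f$, $g$ respects $(s,f(s))$ for all $s$ outside a small set.
\item[(G2)] Every set in $V_1$ of $\kappa$ nodes with distinct origins contains $\kappa$ nodes where $g$ has value $*$.
\end{enumerate}
For (G1) with $f=f^d_{\zeta\eta}$, take a condition with $d\cup\{\zeta,\eta\}\sub E$.

\bigskip

\noindent{\sc Third step: adding subsets of $\kappa$.} Let $I=\bigcup_{\psi\in\Psi}\ran(\psi)$. Let $b$ be a coloring of $T$, $\psi\in\Psi$, and $v$ a small partial function from $T_{\eta_\psi}$ to $\{0,1,*\}$. Define a partial function $b^{\psi,v}$ from $I$ to $2$ by sending $\psi(t)$ to $v(t)$ if $t\in\dom(v)$, and to $b(t)$ otherwise, with $*$ read as ``undefined''. Write $b^\psi$ for $b^{\psi,\emptyset}$. By (G1), $g^\psi\sem g^{\psi'}$ is small whenever $\psi\unlhd\psi'$.

In $V_2$ let $\PP$ consist of the partial functions $p$ from $I$ to $2$ such that $p\sem g^\psi$ is small for some $\psi\in\Psi$, ordered by reverse inclusion. By Lemma~\ref{frame}(i), the union of fewer than $\kappa$ conditions is a condition whenever it is a function. So $\PP$ is $<\kappa$-closed. For small $a\sub I$ and $\epsilon\in2^a$, let $p\oplus\epsilon=p\re(I\sem a)\cup\epsilon$, which is again a condition. The conditions $g^{\psi,v}$ form a dense set of size at most $\chi$.

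If $\eta_\psi=\eta_{\psi'}$ and $\psi(t)=\psi'(t')$, then $t=t'$, as one sees by passing to a common upper bound. So $g^{\psi,v}$ and $g^{\psi',v}$ are compatible. There are $\mu$ pairs $(\eta_\psi,v)$, and thus $\PP$ is $\mu^+$-cc.

\begin{lem}\label{fusion}
In $V_2$, let $U_{j,a}$ be open dense subsets of $\PP$, for $j<\lambda$ and small $a\sub I$. Then there are densely many $p$ such that for each $j$ there are $a$ and $q\in U_{j,a}$ with $q\re(I\sem a)\sub p$.
\end{lem}

\begin{proof}
Fix a condition $p_0=g^{\psi_0,v_0}$, and $\QQ$-names $\dot U_{j,a}$ which are forced to be open dense. In $V_1$, take $M$ and $\psi$ from Lemma~\ref{frame}(iii), with $M$ containing the frame, $\Psi$, $\psi_0$ and the family of names. Let $\eta=\eta_\psi$. We prove the following, for each $j<\lambda$ and each small $a_0\sub\ran(\psi)$:
\begin{itemize}
\item[$(\dagger)$] it is forced that there are $a\supseteq a_0$ and $q\in\dot U_{j,a}$ with $q\re(I\sem a)\sub\dot g^\psi$.
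\end{itemize}
This suffices: let $a_0=\dom(p_0\sem g^\psi)$ and $p=g^\psi\oplus(p_0\re a_0)$.

For each $\gamma\geq\eta$ there is a finite $F_\gamma\sub\eta+1$ containing $\eta$ such that
\begin{equation}\label{walk}
\zeta\leq\xi<\zeta'=\min(F_\gamma\sem\zeta)\quad\text{implies}\quad\rho(\xi,\zeta')\leq\rho(\xi,\gamma)\text{ and }\xi\notin\Delta(\zeta',\gamma).
\end{equation}
To find it, descend from $\eta$ to $0$. From a successor go to its predecessor. From a limit $\sigma$ go to a smaller ordinal that lies above $\Delta(\sigma,\gamma)$ and beyond which (F3) holds for $\sigma$ and $\gamma$.

Let $r=(E,A,w)\in\QQ$. Extending $r$, assume that $\eta\in E$, $\psi^{-1}[a_0]\sub K$, and $F_\gamma\sub E$ for all $\gamma\in E\sem\eta$. The last requirement adds no levels above $\eta$, so it can be met in one step. Put $a=\psi[K\cap T_\eta]$. Choose $r_1=(E_1,A_1,w_1)\leq r$, $\psi_1$ and $v_1$ such that $r_1$ forces $\dot g^\psi\sub\dot g^{\psi_1,v_1}\in\dot U_{j,a}$.

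Take $\alpha<\lambda$ above $A_1$ and above all values of $\rho$ on $E_1$. Let $b_1$ be a coloring satisfying $r_1$. By (L1) and \eqref{ultra}, changing its value to $*$ at all nodes of rank greater than $\alpha$ keeps it a coloring satisfying $r_1$, so assume this has been done. By \eqref{ext}, any finitely many values of $b_1$ are forced by an extension of $r_1$. Hence $b_1^\psi\sub b_1^{\psi_1,v_1}$.

Let $W$ be the set of nodes of rank at most $\alpha$ with level in $\eta\cap\bigcup_{\gamma\in E}X_\alpha(\gamma)$. Let $r\re\eta$ be the part of $r$ below level $\eta$. The sets $a$, $b_1\re W$, $b_1^\psi$ and the components of $r\re\eta$ are subsets of $M$ of size at most $\kappa$, so they belong to $M$. By elementarity, with $r_1,\psi_1,v_1,b_1$ as witnesses, there are $r',\psi',v',b'\in M$ such that
\begin{itemize}
\item $r'\leq r\re\eta$, and $r'$ forces $\dot g^{\psi',v'}\in\dot U_{j,a}$;
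\item $b'$ is a coloring satisfying $r'$, with value $*$ at all nodes of rank greater than $\alpha$;
\item $b'\re W=b_1\re W$, and $q':=(b')^{\psi',v'}$ extends $b_1^\psi$.
\end{itemize}
All levels of $r'$ are below $\eta$, and $\psi'=\psi\circ f$ for some $f=f^d_{\eta'\eta}$ with $\eta'<\eta$.

Define $b$ to be $b'$ on all levels below $\eta$. For $t\in T_E$ of level at least $\eta$, and $u=t\re\eta$, put
\[b(t)=\begin{cases}b_1(t)&\text{if }u\in K,\\ q'(\psi(u))&\text{if }u\notin K,\end{cases}\]
reading ``undefined'' as $*$. Then $b\supseteq w$. We check that $b$ respects each link, and each pair promised by $r$, within its domain. This is clear if both levels are below $\eta$, or if both are at least $\eta$.

So let $(s,t)$ be such a pair with $\lh(s)<\eta\leq\lh(t)=\gamma$, and suppose $b'(s)=i\in2$. Then $\rk(s)\leq\alpha$ and $\lh(s)\in X_\alpha(\gamma)$, so $s\in W$ and $b_1(s)=i$. If $u\in K$, then $b(t)=b_1(t)=i$. If $u\notin K$, it is enough to show $b_1(u)=i$, because $q'\supseteq b_1^\psi$. If $(s,t)$ is promised by $r$, then so is $(s,u)$, and we are done. Assume $s\to t$. By (L3) we may move $s$ up to the largest member of $D(t)\cap[\lh(s),\eta)$, if there is one. So assume $D(t)$ has no member strictly between $\zeta=\lh(s)$ and $\eta$. Let $\zeta'=\min(F_\gamma\sem\zeta)$ and $s'=t\re\zeta'$. By \eqref{walk}, either $s'=s$ or $c(s,s')\leq c(s,t)<\rk(s)$, so $s\to s'$. Also, either $s'=u$ or $(s',u)$ is an $E$-pair, which is promised since $u\notin K$. Thus $b_1(u)=i$.

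Extend $b$ to a coloring of $T$. It satisfies both $r$ and $r'$. By \eqref{ext}, there is a common extension $r^*=(E^*,A^*,b\re K^*)$ with $d\cup\{\eta'\}\sub E^*$ and $\dom(v')\sub K^*$. We claim that $r^*$ forces $\dot g^{\psi',v'}\re(I\sem a)\sub\dot g^\psi$. Let $s\in T_{\eta'}$ with $f(s)\notin K$. If $s\in K^*$, then $f(s)\in K^*$, and $r^*$ forces both functions to agree with $q'$ at $\psi'(s)$. If $s\notin K^*$, then $s\notin\dom(v')$ and $(s,f(s))$ is promised by $r^*$. This proves the claim and $(\dagger)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $V_3$ be a $\PP$-generic extension of $V_2$. For (a), given a name $\dot f$, let $U_{j,a}$ be the set of $q$ such that $q\oplus\epsilon$ decides $\dot f(j)$ for every $\epsilon\in2^a$. This set is open. To see that it is dense, start with any $q$ and run through the $2^{|a|}<\kappa$ many $\epsilon$. At each step find $q'\leq q\oplus\epsilon$ deciding $\dot f(j)$, and add $q'\re(I\sem a)$ to $q$. Take unions at limits. If $q\in U_{j,a}$ and $q\re(I\sem a)\sub p$, then the conditions $q\oplus\epsilon$ are predense below $p$, so $p$ leaves only a small set of possible values for $\dot f(j)$. Thus Lemma~\ref{fusion} gives (a).

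For (b), use as indices the $\lambda$ many pairs $(j,\sigma)$ with $\sigma\in\lambda^{<\kappa}$. Let $U_{(j,\sigma),a}$ be the set of $q$ for which there is $\tau\supseteq\sigma$ such that every $q\oplus\epsilon$ forces $\tau\in\dot O_j$. The same recursion, which now also lengthens $\tau$ at each step, shows that this set is dense. For $p$ as in Lemma~\ref{fusion}, the sets $O_j'=\{\tau:p\Vdash\tau\in\dot O_j\}$ are dense.

By (a), $\lambda$ and $\mu$ remain regular. The other cofinalities are preserved by closure and the chain condition. Counting names gives $2^\lambda\leq\chi$. Finally, enumerate each of the $\chi$ disjoint sets $B$ of Lemma~\ref{frame}(ii) in order type $\kappa$. Transition maps preserve origins, so by (G2) every condition is undefined at $\kappa$ many points of each $B$. By density, the restrictions of the generic function to these sets are pairwise distinct as elements of $2^\kappa$. So $2^\kappa=\chi$.
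\end{proof}

\bigskip

\noindent{\sc The degenerate case.} We now obtain (B) by a termspace argument.

\begin{thm}\label{degenerate}
Let $\kappa$ be inaccessible. Force over $V_3$ to add $\kappa^+$ Cohen reals, either alone or in a product with the Levy collapse making $\kappa=\omega_1$. In the extension
\[2^{<\kappa}=\kappa^+<\cof(\M_\kappa)=\kappa^{++}<2^\kappa=2^{2^{<\kappa}}=\chi.\]
\end{thm}

\begin{proof}
The forcing is $\kappa$-cc and has size $\lambda$, which gives the cardinal arithmetic. Theorem~\ref{slalom} gives $\cof(\M_\kappa)\geq\mu$. In $V_3$ fix names $\dot\sigma_\xi$, $\xi<\lambda$, for members of $2^{<\kappa}$ such that every name for a member of $2^{<\kappa}$ is forced to equal one of them. For $s\in\lambda^{<\kappa}\cap V_3$, let $\dot\pi(s)$ name the concatenation of the $\dot\sigma_{s(\beta)}$, $\beta<\lh(s)$.

Let $\dot A_j$, $j<\kappa$, be names for nowhere dense sets. By the maximal principle, the sets $O_j=\{s:\ \Vdash[\dot\pi(s)]\cap\dot A_j=\emptyset\}$ are open dense. Take $(O_j':j<\kappa)\in V_2$ as in Theorem~\ref{main}(b). In the extension let $B_j=2^\kappa\sem\bigcup_{s\in O'_j}[\pi(s)]$. Then $A_j\sub B_j$. Also $B_j$ is nowhere dense, since every member of $2^{<\kappa}$ has the form $\pi(\langle\xi\rangle)$. The set $\bigcup_jB_j$ depends only on the sequence $(O_j':j<\kappa)$, and $V_2$ contains only $\mu$ such sequences.
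\end{proof}

\section{Dominating numbers}
\label{dominating}

Theorem~\ref{main}(a) says in particular that the $\kappa^{++}$ many functions from $\kappa^+$ to $\kappa$ in $V_2$ dominate those in $V_3$. This gives (C).

\begin{cor}\label{JP}
Assume GCH, let $\kappa$ be $\omega$ or inaccessible, and let $\cf(\chi)>\kappa^{++}$. Some cofinality preserving extension satisfies $2^{<\kappa}=\kappa$, $\dd^{\kappa^+}_\kappa=\kappa^{++}$ and $2^\kappa=2^{\kappa^+}=\chi$. In particular, $\dd^{\omega_1}_\omega<2^{\aleph_1}$ is consistent with ZFC.
\end{cor}

For $\kappa=\omega$, Theorem~\ref{main}(b) also shows that the meager and nowhere dense ideals of the metric space $\omega_1^\omega$ have cofinality at most $\aleph_2$ in this model. So Brian's upper bound $2^{\aleph_1}$ for these cardinals~\cite{Bri23} need not be attained. One cardinal higher the situation changes.

\begin{cor}
Let $\kappa$ be regular and $\lambda=\kappa^{+n}\geq2^{<\kappa}$, where $2\leq n<\omega$. Then $\dd^\lambda_\kappa=2^\lambda$, provided $\dd^\lambda_\kappa\leq\kappa^{+\omega}$ or there is no inner model with a measurable cardinal. For instance, $2^{\aleph_2}<\aleph_\omega$ implies $\dd^{\omega_2}_\omega=2^{\aleph_2}$.
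\end{cor}

\begin{proof}
By Corollary~\ref{zfccor} it suffices to show $\dd^\lambda_\kappa(\in)\leq\dd^\lambda_\kappa$. We show by induction on $k\leq n$ that $\dd^\lambda_\kappa$ many slaloms capture all $f:\lambda\to\kappa^{+k}$. This is clear for $k=0$. By~\cite[Theorem 13]{Br22}, $\dd^\lambda_{\nu^+}\leq\dd^\lambda_\nu$ for regular $\nu<\lambda$. So $\dd^\lambda_\kappa$ many functions $h:\lambda\to\kappa^{+(k+1)}$ strictly bound all such functions. For each $h$, fix injections of the ordinals $h(\gamma)$ into $\kappa^{+k}$ and apply the induction hypothesis.
\end{proof}

The following two problems remain open.

\begin{ques}
Is $\cof(\M_\kappa)=2^{2^{<\kappa}}$ provable in ZFC when $2^{<\kappa}\geq\kappa^{++}$? Is $\dd^{\omega_2}_\omega=2^{\aleph_2}$ provable?
\end{ques}

\begin{ques}
Can $2^{<\kappa}=\kappa^+$ together with $\cof(\M_\kappa)<2^{\kappa^+}$ be forced without an inaccessible cardinal?
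\end{ques}

\end{document}
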